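\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem*{rmk}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}

\title{Hermitian Yang-Mills connections of finite density on $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the admissible Hermitian Yang-Mills connections over Euclidean $\C^n$ with energy growth $O(r^{2n-4})$ in terms of filtered modules over the polynomial ring. In particular, every algebraic reflexive sheaf of rank at least two carries infinitely many such connections with flat tangent cone at infinity.
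\end{abstract}

Over a compact K\"ahler manifold, Hermitian Yang-Mills (HYM) connections are governed by algebraic geometry: a reflexive sheaf carries one exactly when it is polystable \cite{Don85,UY,BS}. Their local singularities are equally algebraic, since Chen and Sun \cite{CS2} have computed the tangent cone at a point from the stalk of the sheaf. Over Euclidean $\C^2$ the corresponding result is Donaldson's description of instantons \cite{Don84}.

In higher dimension the curvature can concentrate at infinity. Li \cite{Li} found that the homogeneous sheaf $\ker(\cO^3\xrightarrow{(x,y,z)}\cO)$ on $\C^3$ has, besides its conical HYM connection, a second one with flat tangent cone at infinity. He predicted many further examples, and asked how the tangent cone at infinity is related to the filtration of holomorphic sections by growth rate. X. Chen \cite{Chen} recently obtained a smooth example on $\C^3$ as a bubble, and studied it assuming an expected compatibility between algebraic compactifications and tangent cones. The general noncompact existence theorems of \cite{Bando,NiRen,JW,Zhang} start from a good approximate solution, or from a sheaf which is locally free along the divisor at infinity.

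\begin{rmk}
Throughout, $n\geq2$ and $B_r\subset\C^n$ is the ball of radius $r$ about $0$. A HYM metric on a reflexive analytic sheaf $E$ is a smooth metric on the locally free locus with $\Lambda F=0$. It is \emph{admissible} if $F\in L^2_{loc}$, and has \emph{finite density} if $\int_{B_r}|F|^2\leq Cr^{2n-4}$ for $r\geq1$. We write $E_r$ for the pullback under $z\mapsto rz$. A \emph{tangent cone at infinity} is a limit of $E_{r_i}$ with $r_i\to\infty$, modulo gauge and away from a set of real codimension 4. The energy lost in the limit is recorded by the \emph{blow-up cycle}.
\end{rmk}

This paper classifies all solutions of finite density. The statement needs two definitions. Let $\cP=\C[z_1,\dots,z_n]$.

A \emph{filtered module} is a finitely generated reflexive $\cP$-module $M$ with a function $d:M\setminus0\to\frac1\ell\Z$, for some integer $\ell\geq1$, which is bounded below and satisfies
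\[
d(s+s')\leq\max(d(s),d(s')),\qquad d(fs)=\deg f+d(s),
\]
where $d(0)=-\infty$. We also require $\gr M=\bigoplus_aM_{\leq a}/M_{<a}$ to be finitely generated. It is automatically torsion-free. The class $[s]\in\gr M$ of $s$ in degree $d(s)$ is the \emph{symbol} of $s$.

A \emph{HYM cone} \cite{CS1} is a graded module with a metric, isomorphic to
\[
N=\bigoplus_j\bigoplus_{k\in\Z}H^0(\PP^{n-1},S_j(k)),\qquad H_c=\bigoplus_j|z|^{2\mu_j}h_j .
\]
Here the $S_j$ are finitely many stable reflexive sheaves of slopes $\mu_j$, the $h_j$ are admissible Hermitian-Einstein metrics pulled back to $\C^n\setminus0$, and $H^0(S_j(k))$ has degree $k+\mu_j$.

\begin{thm}\label{main}
(1) Let $(M,d)$ be a filtered module, and let $H_c$ be a metric making $N=(\gr M)^{**}$ a HYM cone. Then the sheaf $E$ on $\C^n$ defined by $M$ has exactly one admissible HYM metric $H$ such that, for all nonzero $s,s'\in M$,
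\begin{equation}\label{asym}
r^{-d(s)-d(s')}H(s,s')(rz)\longrightarrow H_c([s],[s'])(z)\quad\text{in }L^1_{loc}\text{ as }r\to\infty.
\end{equation}
This metric has finite density. Its holomorphic sections of polynomial growth are the elements of $M$, and $d$ is their growth rate. Its tangent cone at infinity is unique and equals $(N,H_c)$, and the blow-up cycle is the codimension 2 cycle of $N/\gr M$.

(2) Every admissible HYM metric of finite density on a reflexive analytic sheaf over $\C^n$ arises in this way, from a triple $(M,d,H_c)$ which is unique up to isomorphism.
\end{thm}

This answers Li's question. It also extends his theorem from one sheaf on $\C^3$ to every possible sheaf in every dimension:

\begin{thm}\label{flat}
A reflexive analytic sheaf on $\C^n$ has an admissible HYM metric of finite density if and only if it is algebraic. If it is algebraic of rank at least two, then it has infinitely many such metrics with flat tangent cone at infinity, no two of which are related by isomorphisms, rigid motions and dilations.
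\end{thm}

Geometrically, $d$ is a parabolic extension of $E$ to $\PP^n$, and $\gr M$ is its restriction to the hyperplane at infinity. Both may be singular. By Theorem \ref{main}, the reflexive hull of this restriction is always a direct sum of stable sheaves. At a singular point one must in general pass to a further Seshadri degeneration \cite{CS2}. The same asymmetry was discovered for Calabi-Yau metrics by Sun and Zhang \cite{SZ}.

As in \cite{NiRen,Li}, we obtain solutions from Dirichlet problems on large balls. However, we do not model the bubbles. We compare the unknown metric directly with the cone through two rational isomorphisms whose poles meet in codimension 2, and show that the average distance is almost monotone in the radius. For the converse we use the three circle method of Donaldson-Sun \cite{DS} and Chen-Sun \cite{CS1}, together with a construction of holomorphic sections across the bubbling set. Polystability then comes from applying the almost monotonicity to $H$ and its own dilate.

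\section{An ansatz from filtered modules}

We first fix notation and recall three standard facts. The constants $C,c,\delta>0$ may change from line to line. For linear maps, $|\cdot|$ is the Hilbert-Schmidt norm and $\|\cdot\|$ the operator norm. For metrics, $\dist(H,H')=|\log(H^{-1}H')|$. For a polynomial $f$ we put $f^{(r)}(z)=r^{-\deg f}f(rz)$, which tends to the leading form $[f]$ as $r\to\infty$. Likewise $s^{(r)}=r^{-d(s)}s(r\,\cdot)$ is a section of $E_r$.

\begin{itemize}
\item[(A)] For an admissible HYM metric, holomorphic sections of $E$ and of its reflexive tensor powers have locally bounded norm \cite[Theorem 2]{BS}. For any HYM metric and any holomorphic section $s$ of locally bounded norm, $\log|s|$ is subharmonic, also across $\Sing E$. In particular $\sup_{B_{r/2}}\log|s|\leq C\fint_{B_r}\log^+|s|$.
\item[(B)] For a holomorphic bundle over a compact K\"ahler manifold with boundary, the Dirichlet problem for HYM metrics is solvable for all smooth boundary data \cite{Don92}. HYM metrics which are bounded above and below in a holomorphic frame satisfy interior $C^k$ estimates \cite{BS}, \cite[Appendix C]{JW}.
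\item[(C)] If $f$ ranges over a compact family of nonzero polynomials of bounded degree, such as $\{f^{(r)}:1\leq r\leq\infty\}$, then for small $c$ the integrals of $|f|^{-c}$ over a fixed ball or sphere are uniformly bounded.
\end{itemize}

Note that the determinant of a solution of finite density is flat, since its curvature has harmonic coefficients whose mean square over $B_r$ tends to zero. For a HYM cone, a homogeneous generator of $\det N$ has a norm which is homogeneous, smooth and positive. So it has degree $0$ and constant norm.

Now let $(M,d)$ be any filtered module, let $N=(\gr M)^{**}$, and let $m$ be the rank of $N$. We regard $N$ as filtered by top degree. Degrees and symbols extend to rational sections by $d(s/f)=d(s)-\deg f$ and $[s/f]=[s]/[f]$. Call $s_1,\dots,s_m\in M$ an \emph{adapted frame} if the symbols $\sigma_j=[s_j]$ are independent over $\cP$. Every nonzero element of $M$ belongs to an adapted frame. Writing $d_j=d(s_j)$, we have for rational functions $c_j$
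\begin{equation}\label{orth}
d\Big(\sum c_js_j\Big)=\max_j(\deg c_j+d_j),
\end{equation}
and the symbol is the sum of $[c_j]\sigma_j$ over the indices attaining the maximum.

\begin{lem}\label{frames}
The module $M$ has rank $m$. Given a homogeneous generator $\nu$ of $\det N$, there is a generator $\tau$ of $\det M$ such that for every adapted frame the polynomials defined by
\[
\sigma_1\wedge\dots\wedge\sigma_m=p\,\nu,\qquad s_1\wedge\dots\wedge s_m=g\,\tau
\]
satisfy $[g]=p$. There are two adapted frames whose polynomials $p_1,p_2$ are coprime.
\end{lem}

\begin{proof}
Take any first frame. On each component of $\{p_1=0\}$ choose a nonzero point at which the torsion-free module $\gr M$ is locally free. The module $\gr M$ splits according to the degree modulo $\Z$, and each summand is generated away from $0$ by any one of its graded pieces of large degree. General elements of these pieces give a basis at all the chosen points. Their lifts form the second frame.

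Let $e_1,\dots,e_L$ lift homogeneous generators of $\gr M$. By induction on the degree, each $s\in M$ is a sum $\sum f_le_l$ with $\deg f_l+d(e_l)\leq d(s)$. For any adapted frame, Cramer's rule gives $pN\subset\sum\cP\sigma_j$. Hence
\[
pe_l\equiv\sum_kb_{lk}e_k\mod\sum\cP s_j,\qquad\deg b_{lk}+d(e_k)<\deg p+d(e_l).
\]
The polynomial $\det(pI-b)$ has leading form $p^L$ and annihilates $M/\sum\cP s_j$. So $M$ has rank $m$, and $g$ divides a power of this polynomial. Thus $[g]$ divides a power of $p$.

By (\ref{orth}), the rational isomorphism
\begin{equation}\label{Psi}
\Psi:N\dashrightarrow M,\qquad\sigma_j\mapsto s_j
\end{equation}
preserves degrees and symbols, and its determinant sends $\nu$ to $(g/p)\tau$. For two frames, $\Psi'^{-1}\Psi$ tends to the identity under rescaling, so its determinant has leading form 1. Therefore $[g]/p$ is independent of the frame. As $p_1,p_2$ are coprime, this ratio is a polynomial. It divides powers of both $p_1$ and $p_2$, so it is a constant, which we absorb into $\tau$.
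\end{proof}

\begin{eg}
Let $\mathcal E$ be reflexive on $\PP^n$, let $D$ be the hyperplane at infinity, and suppose $(\mathcal E|_D)^{**}$ is polystable of slope $\mu$. Then Theorem \ref{main} applies to the algebraic sections over $\C^n$, with $d$ equal to $\mu$ plus the pole order along $D$.

Li's sheaf is $M=\cP^3/(xe_1+ye_2+ze_3)$, by the Koszul complex. Giving all three generators degree $1/2$ yields the conical solution. Giving them degrees $1,1,0$ yields $\gr M=(x,y)\oplus\cP\subset\cP^2=N$, hence a flat tangent cone with bubbling along the $z$-axis. This recovers the theorem of \cite{Li}.
\end{eg}

Our \emph{ansatz} is the pair of maps $\Psi_1,\Psi_2$ attached by (\ref{Psi}) to two frames with $p_1,p_2$ coprime. We write $g_1,g_2$ for the corresponding polynomials $g$. The map $p_a\Psi_a$ is regular. The next lemma shows that $\Psi_1$ and $\Psi_2$ are close on average.

\begin{lem}\label{lower}
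Let $M$ be a filtered module with $\deg\nu=0$, equipped with a metric such that $|\tau|=1$ and $\sup_{B_r}|s|\leq r^{d(s)+o(1)}$ for each $s\in M$. If a rational automorphism $T$ of $M$ preserves degrees and symbols, then
\[
\fint_{B_r}\log^+\|T^{\pm1}\|\leq Cr^{-\delta},\qquad r\geq1.
\]
This applies in particular to HYM cones. For $M=\cP$ it gives $\fint_{B_r}|\log|f||\leq Cr^{-\delta}$ for every rational function with $[f]=1$.
\end{lem}

\begin{proof}
The map $T-1$ lowers degrees by at least $1/\ell$. Let $Q$ be a common denominator of its matrix in an adapted frame. By (\ref{orth}), its entries in the frame $s_j^{(r)}$ are at most $Cr^{-1/\ell}/|Q^{(r)}|$ on $B_1$. The vectors $s_j^{(r)}$ have norm at most $r^{o(1)}$. Their wedge product has norm $|g^{(r)}|$, because $\deg g=\sum d_j$. So the dual frame has norm at most $r^{o(1)}/|g^{(r)}|$, and
\[
\|T-1\|(rz)\leq Cr^{-1/(2\ell)}|Q^{(r)}g^{(r)}|^{-1}(z).
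\]
Now use $\log(1+x)\leq Cx^c$ and (C). The same argument applies to $T^{-1}$.
\end{proof}

\subsection{Comparison of metrics near infinity}

In this subsection $q_1,q_2$ are polynomials with coprime leading forms.

\begin{lem}\label{slice}
Let $\psi=\log\sum|f_\alpha|^2$, where the $f_\alpha$ are polynomials of degree at most $k$, not all zero. Then, with $c,C$ depending only on $q_1,q_2$,
\[
\int_{B_2}\big(|q_1^{(r)}|+|q_2^{(r)}|\big)^{-c}\,\Delta\psi\leq Ck,\qquad r\geq1.
\]
\end{lem}

\begin{proof}
The positive measure $\partial_j\bar\partial_j\psi$ is the integral of its slices along the lines parallel to the $z_j$-axis, and each slice has mass at most $Ck$. This settles the case where some $q_a$ is constant. Otherwise choose unitary coordinates in which $[q_1][q_2]$ vanishes identically on no axis. The resultant $\rho_{j,r}$ of $q_1^{(r)},q_2^{(r)}$ with respect to $z_j$ is independent of $z_j$, and $|\rho_{j,r}|\leq C(|q_1^{(r)}|+|q_2^{(r)}|)$ on $B_2$. By coprimality, these resultants form a compact family of nonzero polynomials for $1\leq r\leq\infty$. Slicing and (C) give $\int_{B_2}|\rho_{j,r}|^{-c}\partial_j\bar\partial_j\psi\leq Ck$. Sum over $j$.
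\end{proof}

Fix a smooth radial probability density $\beta$, supported in $B_{1/2}$ and positive on $\overline B_{1/4}$. The following almost monotonicity drives both halves of Theorem \ref{main}.

\begin{prop}\label{compare}
Let $(E,H),(E',H')$ be HYM of rank $m$ over $B_R$. Let $\Phi_1,\Phi_2:E\dashrightarrow E'$ be meromorphic isomorphisms such that $q_a\Phi_a$ is holomorphic with locally bounded norm, and suppose
\[
\fint_{B_r}\Big(\log^+\|(\Phi_2^{-1}\Phi_1)^{\pm1}\|+\big|\log|\det\Phi_1|\big|\Big)\leq C_0r^{-\delta_0},\qquad1\leq r\leq R.
\]
Put $u=\log(|\Phi_1|/\sqrt m)$ and $A(r)=\int u(rz)\beta(z)$. Then for $1\leq r\leq R$,
\begin{gather}
\int u(rz)\Delta\varphi(z)\geq-C\|\varphi\|_{C^2}r^{-\delta}\qquad\text{if }0\leq\varphi\in C_c^\infty(B_1),\label{weak}\\
\fint_{B_{r/4}}\dist(\Phi_1^*H',H)\leq C(\eta+\sqrt\eta),\qquad\eta=\max(A(R),0)+r^{-\delta}.\label{close}
\end{gather}
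The constants depend only on $q_1,q_2,m,C_0,\delta_0$.
\end{prop}

\begin{proof}
Put $u_a(z)=\log(|\Phi_a|(rz)/\sqrt m)$. By hypothesis $\|u_1-u_2\|_{L^1(B_1)}\leq Cr^{-\delta_0}$. By (A) we have $\Delta u_a\geq-\kappa_a$, where $\kappa_a=\Delta\log|q_a^{(r)}|$ is a measure carried by $\{q_a^{(r)}=0\}$. For $0<\epsilon\leq1$ let $\theta=\epsilon/(\epsilon+|q_2^{(r)}|^2)$, so that $\|\theta\|_{C^2(B_1)}\leq C/\epsilon$. Write
\[
\int u_1\Delta\varphi=\int u_1\Delta(\theta\varphi)+\int u_2\Delta((1-\theta)\varphi)+\int(u_1-u_2)\Delta((1-\theta)\varphi).
\]
Since $\theta\leq\epsilon^{c/2}|q_2^{(r)}|^{-c}$, Lemma \ref{slice} bounds the first term below by $-\int\theta\varphi\,d\kappa_1\geq-C\epsilon^{c/2}\|\varphi\|_{C^0}$. The second term is nonnegative, because $\theta=1$ on the support of $\kappa_2$. The third is at least $-C\epsilon^{-1}r^{-\delta_0}\|\varphi\|_{C^2}$. Taking $\epsilon=r^{-\delta_0/2}$ proves (\ref{weak}).

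For $\frac12\leq t\leq1$, radial integration gives $\beta-t^{-2n}\beta(\cdot/t)=\Delta\varphi_t$, where $\varphi_t\geq0$ is supported in $B_{1/2}$ and bounded in $C^2$. Hence $A(tr)\leq A(r)+Cr^{-\delta}$. Summing a geometric series gives $A(r)\leq A(R)+Cr^{-\delta}$.

Let $e^{\lambda_j}$ be the singular values of $\Phi_1$, and let $\lambda=\frac1m\log|\det\Phi_1|$ be the mean of the $\lambda_j$. Then $v=u-\lambda=\frac12\log\big(\frac1m\sum e^{2(\lambda_j-\lambda)}\big)$ is nonnegative, and $|\lambda_j-\lambda|\leq C(v+\sqrt v)$. The bound on $A(r)$ and the hypothesis on $\lambda$ give $\fint_{B_{r/4}}v\leq C\eta$, and (\ref{close}) follows.
\end{proof}

\section{Correction into a HYM metric}

Let $(M,d,H_c)$ and $E$ be as in Theorem \ref{main}(1), and normalize $|\nu|=1$. The set $Z=\Sing E$ has codimension at least 3. Choose generators $e_1,\dots,e_L$ of $M$ which include our two adapted frames, and let $K$ be the quotient metric of $\cO^L\to E$. Write the $m$-fold wedge products of the generators as $f_\alpha\tau$, and put $\psi=\log\sum|f_\alpha|^2$. Then $|\tau|_K^2=e^{-\psi}$ and $Z=\{\psi=-\infty\}$.

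\begin{thm}\label{exist}
There is a HYM metric $H$ on $E$ with $|\tau|=1$ such that, for $r\geq1$, $s\in M$ and $a=1,2$,
\begin{equation}\label{rate}
\sup_{B_r}|s|\leq C_sr^{d(s)},\qquad\fint_{B_r}\dist(\Psi_a^*H,H_c)\leq Cr^{-\delta}.
\end{equation}
\end{thm}

\begin{proof}
For any metric on $E$ write $u=\log(|\Psi_1|/\sqrt m)$, the source of $\Psi_1$ carrying $H_c$. Note that $|p_1\Psi_1|\leq C_R\max_l|e_l|$ on $\overline B_R$, by Cramer's rule.

\emph{Boundary data.} The metrics $K_0=e^{\psi/m}K$ and $K_1=|g_1/p_1|^{2/m}(\Psi_1)_*H_c$ both have $|\tau|=1$. Let $\chi$ be a cutoff function with compact support in $\{p_1g_1\neq0\}$. Let $K'$ be the conformal multiple of $\chi K_1+(1-\chi)K_0$ with $|\tau|=1$. The conformal factor is at most 1, by concavity of $\log\det$. So for $K'$ the norms $|e_l|$ are locally bounded on $\C^n$, and $u\leq C_R+|\log|p_1||$ on $\overline B_R$ independently of $\chi$. Where $\chi=1$ we have $u=\frac1m\log|g_1/p_1|$. By (C), the mean of the latter function over $\partial B_R$ tends to 0. We can therefore choose $\chi$, depending on $R$, so that
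\begin{equation}\label{bdry}
\fint_{\partial B_R}u_{K'}\leq o(1)\qquad\text{as }R\to\infty.
\end{equation}

\emph{Solution on $B_R$.} For regular values $\epsilon>0$, solve the Dirichlet problem with data $K'$ on
\[
\Omega_\epsilon=\{(R^2-|z|^2)e^\psi>\epsilon\}\Subset B_R\setminus Z.
\]
By the maximum principle the solutions have $|\tau|=1$ and $|e_l|\leq C_R$. These are two-sided bounds on compact subsets of $B_R\setminus Z$. By (B), a subsequence converges as $\epsilon\to0$ to a HYM metric $H_R$ with the same bounds.

Let $h$ be harmonic in $B_R$ and continuous on its closure, with boundary values above the upper semicontinuous envelope of $\log|p_1\Psi_1|_{K'}$. Fix $\eta>0$. For small $\epsilon$, every point of $\partial\Omega_\epsilon$ is close to $\partial B_R$ or has $\psi$ very negative. So the solution on $\Omega_\epsilon$ satisfies
\[
\log|p_1\Psi_1|+\eta\big(\psi-\sup\nolimits_{B_R}\psi\big)\leq h+\eta
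\]
at the boundary, and hence inside by subharmonicity. Let $\epsilon\to0$, then $\eta\to0$, and take the infimum of $h(0)$. This bounds every spherical mean of $\log|p_1\Psi_1|_{H_R}$ by the mean of $\log|p_1\Psi_1|_{K'}$ over $\partial B_R$. Since $p_1$ is homogeneous, (\ref{bdry}) gives
\begin{equation}\label{near}
\fint_{\partial B_{tR}}u_{H_R}\leq o(1)+|\log t|\deg p_1,\qquad0<t<1.
\end{equation}

\emph{The limit $R\to\infty$.} By Lemmas \ref{frames} and \ref{lower}, Proposition \ref{compare} applies to $\Psi_a:(N,H_c)\dashrightarrow(E,H_R)$ with $q_a=p_a$, and its constants are independent of $R$. Let $\beta'$ be a smooth radial probability density supported in $\{t<|z|<1\}$, where $t>\frac12$. Then $\beta'-\beta=\Delta\varphi$ with $0\leq\varphi\in C_c^\infty(B_1)$. So (\ref{weak}) and (\ref{near}) give $\limsup_{R\to\infty}A(R)\leq|\log t|\deg p_1$. Letting $t\to1$ shows $\limsup A(R)\leq0$. By (\ref{close}),
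\[
\fint_{B_r}\dist(\Psi_1^*H_R,H_c)\leq Cr^{-\delta}+o(1),\qquad1\leq r\leq R/4.
\]

For $s\in M$, the section $g_1s$ is a polynomial combination of the first frame. So (\ref{orth}) gives $r^{-d(s)}|\Psi_1^{-1}s|(rz)\leq C_s/|g_1^{(r)}(z)|$ on $B_1$. Thus $\log^+|s^{(r)}|_{H_R}$ is bounded in $L^1(B_1)$, and (A) gives $\sup_{B_{r/2}}|s|_{H_R}\leq C_sr^{d(s)}$. Together with $|\tau|=1$ and (B), this yields a subsequential limit $H$ on $\C^n\setminus Z$. Fatou's lemma gives (\ref{rate}) for $a=1$, and Lemma \ref{lower} then gives it for $a=2$.
\end{proof}

The construction has used no curvature estimate. We now recover one from Chern-Weil theory.

\begin{lem}\label{energy}
The metric $H$ is admissible and has finite density.
\end{lem}

\begin{proof}
We must bound $\int_{B_1}|F_H|^2$ on $E_r$, uniformly in $r\geq1$. Form $K$ and $\psi$ from the generators $e_l^{(r)}$, and write $H=Ke^S$. On $B_2$ we have $e^S\leq C$ by (\ref{rate}), and $\det e^S=e^\psi\geq|g_1^{(r)}|^2+|g_2^{(r)}|^2$. Hence $|S|\leq C(1+|\psi|)$.

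The metric $K$ is pulled back by a rational map to a Grassmannian, under which the Pl\"ucker form becomes $\ddb\psi$. Therefore $|F_K|\leq C\Delta\psi$. Also, on any plane parallel to a coordinate 2-plane, $|\Tr F_K^2|\leq C(\ddb\psi)^2$, and the integral of the right side is bounded by B\'ezout's theorem. Using Fubini's theorem, Lemma \ref{slice} and (C), we obtain
\begin{equation}\label{three}
\int_{B_2}|\Tr F_K^2\wedge\omega^{n-2}|+\int_{B_2}|S||F_K|+\int_{B_2}|S|^2\leq C,
\end{equation}
where $\omega$ is the Euclidean K\"ahler form.

We compare $H$ and $K$ by the Bott-Chern formula, as in \cite{Don85}. Let $F_t$ be the curvature of $Ke^{tS}$, and $\partial_t$ the $(1,0)$ part of its connection. Put
\[
\eta_t=\sqrt{-1}\Tr(SF_t),\qquad\theta_t=\sqrt{-1}\Tr(\partial_tS\wedge\bar\partial S)\geq0.
\]
From $\dot F_t=\bar\partial\partial_tS$ we get $\frac d{dt}\Tr F_t^2=2\ddb\eta_t$ and $\dot\eta_t=\theta_t-\frac12\ddb|S|^2$. Since $\Lambda\eta_1=0$, integration gives
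\begin{gather*}
\Tr F_H^2-\Tr F_K^2=2\ddb\Big(\eta_0+\int_0^1(1-t)\theta_t\,dt\Big),\\
\int_0^1\Lambda\theta_t\,dt=\tfrac12\Lambda\ddb|S|^2-\Lambda\eta_0.
\end{gather*}
The HYM equation makes $\Tr F_H^2\wedge\omega^{n-2}$ a positive constant multiple of $|F_H|^2\omega^n$. Positivity gives $|\theta_t|\leq C\Lambda\theta_t$. Take $\chi,\zeta\in C_c^\infty(B_{3/2}\setminus\Sing E_r)$ with $0\leq\chi\leq1$ and $\zeta\geq|\nabla^2\chi|$. Testing the first identity against $\chi\omega^{n-2}$ and the second against $\zeta$, we find
\[
\int\chi|F_H|^2\leq C\int\chi|\Tr F_K^2\wedge\omega^{n-2}|+C\int\zeta|S||F_K|+C\int|\Delta\zeta||S|^2.
\]

Fix $r$, and let $\chi$ be a fixed bump function equal to 1 on $B_1$, cut off at distance comparable to $\epsilon$ from $\Sing E_r$. We can take $\zeta=O(\epsilon^{-2})$ and $\Delta\zeta=O(\epsilon^{-4})$ on a shell at such distances, and both uniformly bounded elsewhere. On a slightly wider shell, which has volume $O(\epsilon^6)$, the \L ojasiewicz inequality gives $|\psi|=O(|\log\epsilon|)$. Integration by parts against a cutoff then bounds the integral of $\Delta\psi$ over the shell by $O(\epsilon^4|\log\epsilon|)$. So the shell contributes $O(\epsilon^2\log^2\epsilon)$ to the last two integrals. Let $\epsilon\to0$ and apply (\ref{three}).
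\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
\emph{Asymptotics.} For the $a$-th frame, the Gram matrices of the $s_j^{(r)}$ are locally bounded and have determinant $|g_a^{(r)}|^2$. By (\ref{rate}) they converge in measure to $H_c(\sigma_j,\sigma_k)$, so by (B) they converge smoothly on $\{p_a\neq0\}$. On this set the coefficients of any $s^{(r)}$ in the frame converge to those of $[s]$. Together with the bound on $|s^{(r)}|$, this proves (\ref{asym}). It also shows that $E_r$ converges to $(N,H_c)$ away from $\{p_1=p_2=0\}$, which identifies the tangent cone.

By (\ref{asym}) and (\ref{rate}), each nonzero $s\in M$ has growth rate $d(s)$. If $s$ is any holomorphic section of polynomial growth, Cramer's rule gives $g_1s=\sum c_js_j$, where the $c_j$ are entire of polynomial growth. So $s$ is rational and holomorphic, and lies in $M$.

\emph{Uniqueness.} Let $H'$ be admissible HYM and satisfy (\ref{asym}) \emph{along some sequence} $r_i\to\infty$. By subharmonicity the norms $|s_j^{(r_i)}|_{H'}$ are locally uniformly bounded. So the identity map $\iota:(E,H)\to(E,H')$ satisfies $|\iota|(r_iz)\leq C/|g_1^{(r_i)}(z)|$ on $B_1$, and its singular values at $r_iz$ tend to 1 in measure. By (C), the mean of the subharmonic function $\log^+(|\iota|/\sqrt m)$ over $B_{r_i}$ tends to 0. Hence $|\iota|\leq\sqrt m$ everywhere. The harmonic function $\log|\det\iota|$ is then bounded above, hence constant, hence zero. Equality in the AM-GM inequality gives $H'=H$.

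\emph{Blow-up cycle.} Both cycles in question are supported in $\{p_1=p_2=0\}$. Let $D$ be a small general complex 2-ball, transverse to a component of this set at a general point. The multiplicity of that component in the blow-up cycle is the limit of $\frac1{8\pi^2}\int_D(\Tr F_{E_r}^2-\Tr F_N^2)$ \cite[Lemma 4.1]{SW}, \cite[\S2.1]{CS2}.

Near $D$ the sheaf $N$ is free, and $\gr M$ has a free resolution of length one which stays exact on $D$. The Rees module $\bigoplus_kt^kM_{\leq k/\ell}$ is a flat family over the $t$-line, with fibre $\gr M$ at $0$ and $E_r$ at $t=r^{-1/\ell}$. So the resolution extends to small $t$. Over $\partial D$, identify $E_r$ with $N$ by patching the rescalings of $\Psi_1^{-1}$ and $\Psi_2^{-1}$. We obtain exact complexes $\cO^b\to\cO^{b+m}\to N$ on $\partial D$, continuous in $t$, and hence a class in $K(D,\partial D)$ independent of $t$. At $t=0$ the complex resolves $(N/\gr M)|_D$, so its $\mathrm{ch}_2$ is the length of that sheaf. For $t>0$ its $\mathrm{ch}_2$ is the above integral plus a Chern-Simons term on $\partial D$, which tends to zero. Thus the multiplicities agree.
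\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Algebraicity is necessary by Theorem \ref{main}(2), which is proved in the next section. A reflexive module of rank one is free, so let $M$ have rank $m\geq2$. An embedding $M\subset\cP^L$ induces a filtration $d_0\geq0$. Let $b$ be the degree of its generator $\nu$.

For large $a$, the symbols of degree $a$ generate $\gr_{d_0}M$ away from $0$. Choose $s_1,\dots,s_m,s_m'$ of degree $a$ with general symbols. Two distinct maximal minors of an $m\times(m+1)$ matrix vanish together in codimension 2. So by Bertini's theorem, $(s_1,\dots,s_m)$ and $(s_1,\dots,s_{m-1},s_m')$ are adapted frames with coprime polynomials $p,p'$ of degree $k=ma-b>0$. Define $\lambda:M\to\cP$ by $s_1\wedge\dots\wedge s_{m-1}\wedge s=\lambda(s)\tau$. By Lemma \ref{frames}, $g=\lambda(s_m)$ and $g'=\lambda(s_m')$ have leading forms $p,p'$. Cramer's rule and (\ref{orth}) give
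\begin{equation}\label{rel}
gs_m'=g's_m+\sum_{j<m}c_js_j,\qquad\deg c_j\leq k.
\end{equation}

Define a new degree by
\[
d\Big(\sum f_js_j\Big)=\max(\deg f_1,\dots,\deg f_{m-1},k+\deg f_m)
\]
for rational $f_j$. Since $gM\subset\sum\cP s_j$, this is bounded below on $M\setminus0$ and $\gr_dM\subset p^{-1}\sum\cP[s_j]$. So $(M,d)$ is a filtered module. For the new symbols, (\ref{rel}) reads $p[s_m']=p'[s_m]$. Hence $[s_m]/p$ is regular outside codimension 2, and lies in $N=(\gr_dM)^{**}$. By Lemma \ref{frames} applied to $d$, the wedge product of $[s_1],\dots,[s_{m-1}],[s_m]/p$ generates $\det N$. These elements of degree 0 are therefore a basis of $N$, and Theorem \ref{main}(1) gives a solution with flat tangent cone at infinity.

It remains to distinguish these solutions. The $d_0$-symbols of $s_1,\dots,s_{m-1}$ are independent outside codimension 2, so they span a saturated submodule. If $\lambda(s)\neq0$, we can therefore subtract combinations of $s_1,\dots,s_{m-1}$ from $s$ until $(s_1,\dots,s_{m-1},s)$ is $d_0$-adapted. This does not change $\lambda(s)$, and Lemma \ref{frames} gives $\deg\lambda(s)\geq(m-1)a-b$. We always have $d(s)\geq\deg\lambda(s)$. So among any $m$ generically independent sections, one has growth rate at least $(m-1)a-b$. The least $t$ for which $M_{\leq t}$ spans the generic fibre is invariant under the stated equivalences, and it tends to infinity with $a$.
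\end{proof}

\section{Recovering the filtered module}

We now prove Theorem \ref{main}(2). Let $(E,H)$ be admissible HYM of rank $m$ and finite density. We use the following compactness statement.

\begin{itemize}
\item[(D)] Every sequence $r_i\to\infty$ has a subsequence along which $E_{r_i}$ converges to a HYM cone $N_\infty$. The convergence is smooth, modulo unitary gauge, on compact subsets of the complement of a closed set $\Sigma$ of locally finite $(2n-4)$-dimensional Hausdorff measure.
\end{itemize}

Indeed, monotonicity and $\epsilon$-regularity for admissible connections \cite{Tian,TT} give the convergence, and the limit is admissible on a reflexive sheaf by \cite{BS}. Since the density has a finite limit, the monotonicity formula forces the radial component of the limiting curvature to vanish. Such a connection is a HYM cone by \cite[Theorem 2.23]{CS1}.

Put $\|s\|_r^2=\fint_{B_r}|s|^2$. By (A) and Hartogs extension \cite{Shiffman}, holomorphic sections of $E_{r_i}$ which are bounded in $L^2$ on a ball subconverge to a holomorphic section of $N_\infty$, and their $L^2$ norms converge on smaller balls. A section $\sigma$ of a cone is the orthogonal sum of its homogeneous parts, whose degrees lie in $\Gamma=\frac1{m!}\Z$. Thus $\|\sigma\|_t^2=\sum_{b\in\Gamma}c_bt^{2b}$ with $c_b\geq0$.

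From now on all $r_i$ are powers of 2. The next lemma is the version at infinity of the convexity argument in \cite{DS,CS1}.

\begin{lem}\label{circles}
For $a\notin\Gamma$ there is $r_a$ such that, for $r\geq r_a$ and any holomorphic $s\neq0$ on $B_{2r}$,
\[
\|s\|_{2r}\leq2^a\|s\|_r\quad\Longrightarrow\quad\|s\|_r<2^a\|s\|_{r/2}.
\]
\end{lem}

\begin{proof}
Otherwise we obtain a section of a cone with $\|\sigma\|_1=1$, $\|\sigma\|_2\leq2^a$ and $\|\sigma\|_{1/2}\leq2^{-a}$. Then $\sum c_b=1$ and $\sum c_b(4^{b-a}+4^{a-b})\leq2$. This is impossible, because $b\neq a$.
\end{proof}

Let $M$ be the module of holomorphic sections of polynomial growth. For $s\in M\setminus0$, Lemma \ref{circles} shows that $\|s\|_{2r}/\|s\|_r$ has a finite limit $2^{d(s)}$ along powers of 2. So $\sup_{B_r}|s|=r^{d(s)+o(1)}$. The rescalings of $s/\|s\|_{r_i}$ subconverge to a nonzero homogeneous section of $N_\infty$ of degree $d(s)$. It follows that $0\leq d(s)\in\Gamma$ and $d(fs)=\deg f+d(s)$.

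\subsection{Sections of polynomial growth}

We do not yet know that $M\neq0$. Fix a sequence as in (D). Call a germ of $N_\infty$ at $0$ \emph{liftable} if, on some fixed ball, it is the limit of uniformly bounded holomorphic sections of $E_{r_i}$. Liftable germs form an $\cO_0$-module. On surfaces, Zhou \cite{Zhou} constructs such lifts by weighted $L^2$ estimates. We count jumping lines instead, in the spirit of \cite{Atiyah}.

\begin{lem}\label{lift}
After passing to a subsequence, there are coprime nonzero germs $h,h'\in\cO_0$ such that $h\sigma$ and $h'\sigma$ are liftable for every germ $\sigma$ of $N_\infty$.
\end{lem}

\begin{proof}
We claim that for almost every direction $v$ there are, along a subsequence, $m$ liftable germs with determinant $h\neq0$, such that $v$ is tangent to every component of $\{h=0\}$. Granting this, repeat the construction with a direction which is not everywhere tangent to any of these components. The second determinant $h'$ is coprime to $h$, and Cramer's rule finishes the proof.

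We use twice the following fact \cite{Shiffman}. A closed subset of a ball about $0$ in $\C^k$ with zero $(2k-1)$-dimensional measure meets almost every line through $0$ in a set of zero length. It therefore misses some small circles about $0$ in that line.

\emph{Step 1: meromorphic frames.} Take unitary coordinates $(\xi,y)\in\C^{n-1}\times\C$ with $v=\partial_y$. Choose a ball $U$ about $0$ and an annulus $V=\{\rho_1<|y|<\rho_2\}$ such that $\Sigma$ misses $\overline U\times\overline V$. Let $Y\subset U$ be the projection of $\Sigma\cap(U\times\{|y|\leq\rho_1\})$. It is closed and has locally finite $(2n-4)$-dimensional measure, so $U\setminus Y$ is connected.

By the Oka-Grauert principle, $N_\infty$ has a holomorphic frame $t_\infty$ on $U\times V$. After multiplying by a matrix function of $y$, we may assume that it extends to a frame along one disc $\{\xi_0\}\times\{|y|<\rho_2\}$ with $\xi_0\notin Y$. Shrink $U$ and $V$ slightly. The convergence is smooth on $U\times V$, so H\"ormander's estimate gives holomorphic frames $t_i\to t_\infty$ of $E_{r_i}$ there. Use these frames to glue in the trivial bundle over $\{\rho_1<|y|\leq\infty\}$. This gives reflexive sheaves $\hat E_i$ on $U\times\PP^1$, for $i\leq\infty$. With $\pi$ the projection to $U$, restriction to $y=\infty$ gives an exact sequence
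\begin{equation}\label{push}
0\to\pi_*\hat E_i(-1)\to\pi_*\hat E_i\to\cO_U^m\to R^1\pi_*\hat E_i(-1).
\end{equation}

Let $X$ be the union of $Y$ and the support of $R^1\pi_*\hat E_\infty(-1)$. That support is analytic and misses $\xi_0$. On the fibres over $U\setminus X$ the bundle $\hat E_\infty$ has degree zero and $H^1(\hat E_\infty(-1))=0$, so it is trivial. Equivalently, the fibrewise $\bar\partial$ operator of $\hat E_\infty(-1)$ is invertible. Over compact subsets of $U\setminus X$ the same holds for $\hat E_i$ with $i$ large. There $\hat E_i$ has a unique holomorphic frame $\phi_i$ which is standard at $y=\infty$, and $\phi_i\to\phi_\infty$ smoothly. For large $i$ the first term of (\ref{push}) vanishes and the last is torsion. So $\phi_i$ extends meromorphically, with polar divisor pulled back from $U$.

Choose unitary coordinates $\xi=(w,x)\in\C^{n-2}\times\C$ and a domain $U'=\{|w|<\rho',|x|<\rho\}\Subset U$ such that $X$ misses $\{|w|\leq\rho',|x|=\rho\}$. The polar divisor in $U'$ is defined by a monic polynomial $P_i(w,x)$ in $x$, with all roots in $|x|<\rho$. By reflexivity $P_i\phi_i$ is holomorphic.

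\emph{Step 2: the degrees of the $P_i$ are bounded.} For almost every $w$, the slice at $w$ misses $\Sing E_{r_i}$, and $P_i\phi_i$ vanishes identically on no fibre in the slice. Indeed, the loci to be avoided have dimension at most $n-3$ in $U'$. By Fubini's theorem we can choose such a slice on which $\int|F|^2\leq C$, with $C$ independent of $i$.

Near $|x|=\rho$, use $\phi_i$ to glue this slice of $\hat E_i$ to a trivial bundle. We get a bundle $\mathcal G_i$ on $\PP^1\times\PP^1$ which is trivial along $x=\infty$ and $y=\infty$, so $c_1(\mathcal G_i)=0$. All gluing takes place in regions of smooth convergence. Interpolating the metrics there, Chern-Weil theory gives $c_2(\mathcal G_i)\leq C$. By Riemann-Roch,
\[
\operatorname{length}R^1\pi_*\mathcal G_i(0,-1)=-\chi(\mathcal G_i(0,-1))=c_2(\mathcal G_i).
\]
The sequence (\ref{push}) for $\mathcal G_i$ shows that a nonzero polynomial in $x$ of degree at most $c_2(\mathcal G_i)$ clears the poles of $\phi_i$ on the slice. By the choice of $w$, it is divisible by $P_i(w,\cdot)$. Thus $\deg P_i\leq C$.

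\emph{Step 3: the limit.} Along a subsequence, $P_i$ converges to a monic polynomial $P_\infty$ whose zeros lie in $X$. Let $s$ be a member of $P_i\phi_i$, and fix $\rho_1<\rho_3<\rho_2$. The maximum principle in $x$, applied in the frame $t_i$, bounds $|s|$ uniformly on $U'\times\{|y|=\rho_3\}$. On almost every disc $\{\xi\}\times\{|y|<\rho_3\}$ the metric is smooth and $\Delta_y\log(1+|s|^2)\geq-C|F|$. Integrate this against $\rho_3^2-|y|^2$, and then over $\xi$. This bounds $\log(1+|s|^2)$ in $L^1$, so by (A) the sections are uniformly bounded near $0$.

Their limit $P_\infty\phi_\infty$ is therefore liftable, and its determinant $h$ vanishes only over $X$. Since $X$ has empty interior, $\partial_y$ is tangent to every component of $\{h=0\}$.
\end{proof}

\begin{lem}\label{count}
There is a homogeneous ideal $I\subset\cP$, whose zero set has codimension at least 2, such that $\dim M_{\leq k}\geq\dim(IN_\infty)_{\leq k}$ for all real $k$.
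\end{lem}

\begin{proof}
Let $I$ be generated by the lowest order terms of the elements of $(h,h')$. It defines the tangent cone of $\{h=h'=0\}$, which has codimension at least 2. Choose $a>k$ with $\Gamma\cap(k,a]=\emptyset$. By Lemma \ref{lift} there are liftable germs whose lowest order terms form a homogeneous basis of $(IN_\infty)_{\leq k}$. For a sufficiently small power $\epsilon$ of 2, every nonzero element of their span satisfies $\|\sigma\|_{2\epsilon}<2^a\|\sigma\|_\epsilon$.

For large $i$, the lifts span a space of the same dimension on which $\|s\|_{2r}\leq2^a\|s\|_r$ at $r=\epsilon r_i$. By Lemma \ref{circles}, this holds for all powers of 2 between $r_a$ and $\epsilon r_i$. Take bases which are orthonormal on a fixed large ball, and let $i\to\infty$. The limits are orthonormal global sections with $d\leq a$, hence with $d\leq k$.
\end{proof}

\begin{prop}\label{algebraic}
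The pair $(M,d)$ is a filtered module whose sheaf is $E$. Moreover $\deg\nu=0$ and $|\tau|$ is constant.
\end{prop}

\begin{proof}
Let $m'\geq1$ be the generic rank of the span of $M$ in $E$. The saturation of the top exterior power of this span in $(\wedge^{m'}E)^{**}$ is a line bundle on $\C^n$, so it has a generator $\tau'$. For independent $s_j\in M$, write $s_1\wedge\dots\wedge s_{m'}=f\tau'$ with $f$ entire. The spherical means of $\log|\tau'|$ increase, so
\begin{equation}\label{jensen}
\fint_{\partial B_r}\log|f|\leq\Big(\sum d(s_j)+o(1)\Big)\log r.
\end{equation}
By Jensen's formula the divisor of $f$ has volume $O(r^{2n-2})$ in $B_r$, and such a divisor is algebraic \cite{Stoll}. Changing $\tau'$, we may assume that one such $f$ is a polynomial. Then the spherical means of $\log^+|\tau'|$, and hence of $|\log|\tau'||$, are $O(\log r)$. So the means of $\log^+|f|$ are $O(\log r)$ for every choice of the $s_j$. Thus every $f$ is a polynomial, and $\deg f\leq\sum d(s_j)$ by (\ref{jensen}).

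Choose the $s_j$ to minimize $\sum d(s_j)-\deg f$. Their symbols are independent, since a homogeneous relation $\sum c_j[s_j]=0$ with $c_1\neq0$ would let us lower this quantity by replacing $s_1$ with $\sum c_js_j$. Cramer's rule gives $fM\subset\sum\cP s_j$, and hence $[f]\gr M\subset\sum\cP[s_j]$. So $M$ and $\gr M$ are finitely generated of rank $m'$. An element of $M^{**}$ is a holomorphic section $s$ of $E$ with $fs\in M$. It has polynomial growth by (A) and (C), so $M$ is reflexive.

Let $G$ be a finitely generated graded module whose determinant is generated in degree $b$. A graded free resolution shows that, as $t\to0^+$,
\[
t\int e^{-tk}\dim G_{\leq k}\,dk=\sum_ae^{-ta}\dim G_a=\frac{\operatorname{rank}G-bt+O(t^2)}{(1-e^{-t})^n}.
\]
The module $IN_\infty$ has rank $m$ and $b=0$. Lemma \ref{count} therefore forces $m'=m$ and $\deg\nu\leq0$.

Now take $\tau'$ to be a parallel unit section of $\det E$, and write $\tau=f_0\tau'$. For an adapted frame we have $f=gf_0$, so $f_0$ is entire and rational, hence a polynomial. Lemma \ref{frames} gives $\deg g=\sum d_j-\deg\nu$, while $\deg f\leq\sum d_j$. Thus $0\leq\deg f_0\leq\deg\nu\leq0$. The map from the sheaf of $M$ to $E$ has constant nonzero determinant, so it is an isomorphism of reflexive sheaves.
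\end{proof}

\subsection{Convergence at infinity}

Normalize $|\tau|=1$. It remains to remove the factor $r^{o(1)}$ from the growth of sections. This is the step which excludes strictly semistable behaviour.

\begin{prop}\label{sharp}
Every $s\in M$ satisfies $\sup_{B_r}|s|\leq C_sr^{d(s)}$ for $r\geq1$.
\end{prop}

\begin{proof}
Take two adapted frames with $p_1,p_2$ coprime, the first containing the given section. Each defines a rational isomorphism from $E$ to its dilate,
\[
\Phi_a:E\dashrightarrow E_2,\qquad s_j\mapsto s_j^{(2)}.
\]
For a rational section $s=\sum c_js_j$ we have
\begin{equation}\label{dilate}
\Phi_as=2^{-d(s)}(s+s')(2\,\cdot),\qquad s'=\sum_j\big(2^{d(s)-d_j}c_j(\cdot/2)-c_j\big)s_j,
\end{equation}
and $d(s')<d(s)$ by (\ref{orth}). So $\Phi_2^{-1}\Phi_1$ preserves degrees and symbols. Also $g_a\Phi_a$ is holomorphic, and $|\det\Phi_1|=|g_1^{(2)}/g_1|$. By Lemma \ref{lower}, Proposition \ref{compare} applies with $q_a=g_a$, for every $R$ and with fixed constants. We claim that $\limsup A(r_i)\leq0$ along a subsequence.

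Choose a complement $M_b$ of $M_{<b}$ in each $M_{\leq b}$. Along powers of 2, the ratio $\|s\|_{2r}/\|s\|_r$ tends to $2^b$ \emph{uniformly} on $M_b\setminus0$. For the upper bound, apply Lemma \ref{circles} inwards from infinity, with an exponent slightly above $b$. For the lower bound, take $a\notin\Gamma$ slightly below $b$. The condition $\|s\|_{2r}>2^a\|s\|_r$ is open in $s$, and it propagates outwards from any $r\geq r_a$. Compactness of $\PP(M_b)$ gives the uniformity. In particular $\|s\|_r=r^{b+o(1)}\|s\|_1$ uniformly on $M_b$.

Consequently, $\|\cdot\|_{r_i}$-orthonormal bases of $M_b$ subconverge after rescaling to orthonormal homogeneous sections of $N_\infty$ of degree $b$. For $b\leq k$ these limits span a space of dimension $\dim M_{\leq k}\sim mk^n/n!$. On the other hand, a subspace of $(N_\infty)_{\leq k}$ of generic rank less than $m$ has dimension at most $(m-1+o(1))k^n/n!$. To see this, embed $N_\infty$ in a graded free module of rank $m$ and project injectively to $m-1$ coordinates. So for large $k$ the limits span the generic fibre. We obtain $t_{ij}\in M_{b_j}$, for $1\leq j\leq m$, with $\|t_{ij}\|_{r_i}=1$, whose rescalings converge to generically independent homogeneous sections.

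By homogeneity, the Gram matrices of $t_{ij}(r_iz)$ and of $2^{-b_j}t_{ij}(2r_iz)$ have the same nondegenerate limit for almost every $z$. Apply (\ref{dilate}) to a fixed basis of each $M_{b_j}$, and use $\|t_{ij}\|_1=r_i^{-b_j+o(1)}$. This gives, on $B_1$,
\[
\big|(\Phi_1t_{ij})(r_iz)-2^{-b_j}t_{ij}(2r_iz)\big|\leq r_i^{-1/m!+o(1)}\big|g_1^{(r_i)}g_1^{(2r_i)}\big|^{-1}(z).
\]
Hence $|\Phi_1|(r_iz)\to\sqrt m$ almost everywhere. Moreover
\[
|\Phi_1|(r_iz)\leq C\big|Q_i\,g_1^{(r_i)}g_1^{(2r_i)}\big|^{-1}(z),\qquad Q_i(z)=\frac{t_{i1}\wedge\dots\wedge t_{im}}{\tau}(r_iz).
\]
The $Q_i$ are polynomials of bounded degree, and they subconverge to a nonzero one. By (C) the functions $\log^+|\Phi_1|(r_iz)$ are uniformly integrable, which proves the claim.

Let $G_r$ be the Gram matrix of the first frame $s_j^{(r)}$. Letting $R=r_i\to\infty$ in (\ref{close}) gives
\[
\int_{B_1}\dist(G_r,G_{2r})\leq Cr^{-\delta}.
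\]
This is summable over powers of 2. So $\log^+|s_j^{(r)}|$ stays bounded in $L^1(B_1)$ along these radii, and (A) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
By Proposition \ref{sharp} and finite generation, we may pass to a subsequence along which $s^{(r_i)}$ converges for every nonzero $s\in M$. The limit is homogeneous of degree $d(s)$, possibly zero, and depends only on $[s]$. This defines a graded homomorphism $\gr M\to N_\infty$, which extends to $\phi:N\to N_\infty$. For an adapted frame,
\[
|\phi\sigma_1\wedge\dots\wedge\phi\sigma_m|=\lim|g^{(r_i)}|=|p|.
\]
So $\det\phi$ sends $\nu$ to a unit section, and $\phi$ is an isomorphism.

Let $H_c$ be the pullback of the cone metric by $\phi$. Then $H$ satisfies (\ref{asym}) along $r_i$. The uniqueness argument in part (1) used only one sequence, so $H$ is the metric constructed there from $(M,d,H_c)$. Finally, part (1) recovers $M$, $d$ and $H_c$ from $(E,H)$, so the triple is unique up to isomorphism.
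\end{proof}

As a consequence, every solution of finite density approaches its tangent cone at infinity at a polynomial rate, in the averaged sense of (\ref{rate}). Our method gives no pointwise description near the blow-up cycle, of the kind Li obtained for his example from the ADHM construction. Reading off the transverse instantons and their scales from $(M,d)$ is a natural next problem.

\end{document}
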